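# The Seshadri constant of a very general abelian variety is asymptotically maximal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general complex polarized abelian variety $(A,L)$ of dimension $g$ has Seshadri constant $(1-o(1))(L^g)^{1/g}$ as $g\to\infty$, uniformly in the polarization type. In particular $\varepsilon(\Theta)\sim g/e$ for a very general principal polarization. This closes the gap of a factor four between the volume bound and the lower bounds of Lazarsfeld and Bauer. The main tool is a sharp, dimension-free lower bound for the Seshadri constant in terms of Hermitian Gram determinants of periods.

## 1. Introduction

Let $(A,L)$ be a complex polarized abelian variety of dimension $g$. Put
$$\varepsilon(L)=\inf_{C\ni 0}\frac{L\cdot C}{\operatorname{mult}_0C},\qquad \mu(L)=\sup_{m\ge1,\ D\in|mL|}\frac{\operatorname{mult}_0D}{m},$$
where $C$ runs over irreducible curves. These are the nef and pseudoeffective thresholds of $L$ on the blow-up of the origin, and
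$$\varepsilon(L)\le (L^g)^{1/g}\le\mu(L).$$

Steffens [St] asked when a Seshadri constant attains this volume bound. He showed that $\varepsilon(\Theta)=4/3<\sqrt2$ on a general principally polarized abelian surface, and took up the problem of estimating $\varepsilon(\Theta)$ in dimension $g$. For $g=3$ the general value is $12/7$ [BSz]; see [De] for further results.

### Previous bounds

Write $A=V/\Lambda$, and give $V$ the Hermitian form $\langle\,,\rangle$ of the polarization. Lazarsfeld [La] proved that
$$\varepsilon(L)\ge\frac{\pi}{4}\min_{0\ne\lambda\in\Lambda}|\lambda|^2. \tag{1.1}$$
Combined with the averaging method of Buser and Sarnak [BS], this gives
$$\varepsilon(L)\ge\tfrac14\,(2L^g)^{1/g}$$
for very general $(A,L)$. This bound is due to Lazarsfeld for principal polarizations and to Bauer [Ba] for all types. To my knowledge, the asymptotic constant $1/4$ has not been improved for principal polarizations. No choice of lattice in (1.1) can raise it above $1/2$, by Blichfeldt's bound on Hermite's constant. For multiplicities of divisors, the standard bound is $\mu(\Theta)\le g$ [EL].

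The volume bound is attained on non-algebraic tori without positive-dimensional proper subvarieties, by the Demailly–Păun theorem [DP]; see [EV, LW]. That argument does not apply to abelian varieties. The recent work on Nagata's conjecture and its generalizations (see [Te]) and on irrational Seshadri constants [LU, Ro] concerns surfaces or sufficiently many points.

### Results

**Theorem A.** *There are absolute constants $C$ and $g_0$ such that, for every $g\ge g_0$ and every polarization type, a very general $(A,L)$ of that type satisfies*
$$\Big(1-C\,\frac{\log g}{g^{1/7}}\Big)(L^g)^{1/g}\le\varepsilon(L)\le\mu(L)\le\Big(1+C\,\frac{\log g}{g}\Big)(L^g)^{1/g}.$$
*In particular, $\varepsilon(\Theta)\sim\mu(\Theta)\sim g/e$ for a very general principally polarized abelian variety.*

**Corollary.** *For every $r\ge1$, the Seshadri constant of such an $(A,L)$ at $r$ very general points is at least $(1-Cg^{-1/7}\log g)(L^g/r)^{1/g}$.*

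We do not decide whether $\varepsilon(L)=(L^g)^{1/g}$ holds exactly for large $g$.

The lower bound is the main part of Theorem A. It follows from the next two theorems. Say that a discrete subgroup $\Lambda$ of a Hermitian space satisfies $\mathrm G(n,R)$ if
$$\det\big(\langle v_i,v_j\rangle\big)_{1\le i,j\le k}\ \ge\ R^{2k}$$
for all $k\le n$ and all $\mathbb R$-linearly independent $v_1,\dots,v_k\in\Lambda$ of length at most $Re^{n^4}$.

**Theorem B.** *There is an absolute constant $n_0$ such that, if $n\ge n_0$ and the period lattice of a polarized abelian variety $(A,L)$ satisfies $\mathrm G(n,R)$, then*
$$\varepsilon(L)\ge\pi R^2\Big(1-\frac{11\log n}{n}\Big).$$

**Theorem C.** *Let $n$ be sufficiently large and $g\ge32n^7$. For every type $(d_1,\dots,d_g)$ there is a polarized abelian variety of that type whose period lattice satisfies $\mathrm G(n,R)$ with*
$$\pi R^2=e^{-1/n}\,\frac ge\,(d_1\cdots d_g)^{1/g}.$$

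Theorem C and the volume bound show that the constant $\pi$ in Theorem B is optimal.

### Method

Inequality (1.1) comes from disjoint balls around the lattice points. We use balls of twice the radius, which overlap. The analogy is with passing from unique decoding to list decoding.

To handle the overlaps, we let a potential have additional logarithmic poles along complex affine spans of lattice points, with weights inversely proportional to Gram determinants. Submodularity of these determinants forces the spans that matter at any one point to form a flag, as in the canonical filtration of a Euclidean lattice [Gr]. This makes the potential plurisubharmonic (§3). We then remove the additional poles by gluing with maxima, a technique familiar from [DP], with bounds independent of the dimension (§4). Theorem C extends the averaging of [BS, Ba] from vectors to tuples (§5).

**Remark.** Proposition 3 of the 1995 preprint version of [St] states an upper bound for $\varepsilon(\Theta)$ asymptotic to $g/(4e)$, which would contradict Theorem A. Its proof takes the class of $[2]_*\Theta$ to be $4\Theta$. The class is $4^{g-1}\Theta$, because $[2]^*\Theta\equiv4\Theta$ and $\deg[2]=4^g$. The corrected argument gives $\varepsilon(\Theta)^{g-1}\le 2^{g-1}g!/(2^g-1)$, which is weaker than the volume bound for $g\ge3$.

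## 2. Three lemmas

Let $V$ be a finite-dimensional Hermitian space. A function $u$ is *$a$-psh* if $u+a|z|^2$ is plurisubharmonic (psh). For $S\subset V$ put
$$\ell_S(z)=\log\min\{1,\operatorname{dist}(z,S)^2\},\qquad \operatorname{dist}(z,\emptyset)=\infty .$$
For functions with poles, $|u-v|\le K$ means $v-K\le u\le v+K$.

We use the following gluing principle. Let $U=U_1\cup U_2$ be a union of open sets, and let $u_i$ be $a$-psh on $U_i$. Suppose that $u_2\le u_1$ wherever both are defined near each point of $U\setminus U_2$, and symmetrically. Then the pointwise maximum of those $u_i$ that are defined is $a$-psh on $U$.

For a discrete subgroup $M\subset V$ with basis $(v_i)$, put
$$h(M)=\det(\langle v_i,v_j\rangle),\qquad h_{\mathbb R}(M)=\det(\operatorname{Re}\langle v_i,v_j\rangle).$$
Empty determinants equal $1$. A subgroup of a free abelian group is *primitive* if the quotient is torsion free. We write $P\vee P'$ for the smallest primitive subgroup containing $P+P'$.

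**Lemma 2.1.**

*(a) Let $\Gamma$ be free abelian of finite rank, with a positive semidefinite Hermitian form on $\Gamma\otimes\mathbb C$. The Gram determinants $\Delta$ of primitive subgroups satisfy*
$$\Delta(P\vee P')\,\Delta(P\cap P')\le\Delta(P)\,\Delta(P').$$

*(b) If $M'\subset M$ are discrete subgroups of $V$, then $h(M)/h_{\mathbb R}(M)\le h(M')/h_{\mathbb R}(M')\le1$.*

*Proof.* (a) Extend a basis of $P\cap P'$ to bases of $P$ and of $P'$. The union is a basis of $P+P'$. Apply the Hadamard–Fischer–Koteljanskii inequality $\det H_{I\cup J}\det H_{I\cap J}\le\det H_I\det H_J$ for principal minors of a positive semidefinite matrix [HJ, §7.8]. Passing from $P+P'$ to $P\vee P'$ divides the determinant by the square of the index.

(b) The ratio depends only on the real span. In a real orthonormal basis of that span, the Hermitian Gram matrix is $I+i\Omega$, where $\Omega$ is real and skew with singular values $s_j\le1$. The ratio equals $\prod_j(1-s_j^2)^{1/2}$. Restricting to a subspace does not increase the $j$-th largest singular value. ∎

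For $\sigma,u\ge0$ define
$$\varphi_\sigma(u)=-\int_1^\infty(\sigma-cu)_+\frac{dc}{c}.$$
This equals $\sigma\log(u/\sigma)+\sigma-u$ for $u<\sigma$, and $0$ for $u\ge\sigma$. The function $u+\varphi_\sigma(u)$ is increasing and convex in $\log u$. Hence $|f|^2+\varphi_\sigma(|f|^2)$ is psh for every holomorphic vector-valued $f$. For $0<\sigma\le1$,
$$\log\min\{1,u\}\le\varphi_\sigma(u)\le1+\sigma\log u. \tag{2.1}$$

**Lemma 2.2.** *Consider a finite family of proper complex affine subspaces $F\subset V$ with weights $0<\sigma_F\le1$, and let $Z$ be their union. Put*
$$v(z,c)=\max\Big\{0,\ \max_F\big(\sigma_F-c\operatorname{dist}(z,F)^2\big)\Big\},\qquad \Phi(z)=-\int_1^\infty v(z,c)\frac{dc}{c}.$$
*Then $\ell_Z\le\Phi\le0$, and $\Phi\le1+\sigma\log\operatorname{dist}(\cdot,F)^2$ whenever $0<\sigma\le\sigma_F$.*

*Call $F$ active at $z$ if $\sigma_F-c\operatorname{dist}(z,F)^2=v(z,c)$ for some $c\ge1$. If at each $z$ the active subspaces are totally ordered by inclusion, then $\Phi$ is $1$-psh.*

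*Proof.* The bounds follow from (2.1). The function $\Phi$ is continuous off $Z$ and tends to $-\infty$ at $Z$. By the local sub-mean-value criterion, it suffices to find, near each $z_0\notin Z$, a $1$-psh function below $\Phi$ that equals $\Phi$ at $z_0$.

Near $z_0$ only a compact range of $c$ contributes. So we may discard the subspaces that are not active at $z_0$ without changing $\Phi$ near $z_0$. Let the remaining ones be $F_1\subsetneq\dots\subsetneq F_{p-1}$, keeping the largest weight if a subspace is repeated. Add $F_p=V$ with weight $0$. Put
$$d_i(z)=\operatorname{dist}(z,F_i)^2,\qquad x_j=d_{j-1}-d_j\quad(2\le j\le p).$$
Then $x_j$ is the squared norm of the holomorphic map $\operatorname{pr}_{F_j}-\operatorname{pr}_{F_{j-1}}$.

The function $f(u)=\inf_{c\ge1}(v(z_0,c)+cu)$ is increasing and concave on $[0,\infty)$, with $f(0)=0$. Put $s_j=f(d_{j-1}(z_0))-f(d_j(z_0))\ge0$. Since $\sigma_{F_i}\le f(d_i(z_0))=\sum_{j>i}s_j$ and $d_i=\sum_{j>i}x_j$, we have
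$$v(z,c)\le\sum_j\big(s_j-cx_j(z)\big)_+ .$$
At $z=z_0$, concavity of $f$ shows that no negative number $s_j-cx_j$ comes after a positive one. So the sum equals $f(d_i(z_0))-cd_i(z_0)$ for some $i$, and this is at most $v(z_0,c)$. Thus equality holds at $z_0$. Integrating in $c$ gives
$$\Phi+|z|^2\ \ge\ (|z|^2-d_1)+\sum_j\big(x_j+\varphi_{s_j}(x_j)\big),$$
with equality at $z_0$. The right side is psh. ∎

**Lemma 2.3.** *There is an absolute constant $C_0$ with the following property. Let $M\subset V$ be discrete of rank $k<\dim V$, and let $0<b\le1$. Suppose that $h(M')\ge b$ for all subgroups $M'\subset M$. Then there is a $\frac12$-psh function $W$ on $V$ with $|W-\ell_M|\le C_0^{k+1}/b$.*

*Proof.* We use induction on $k$; implied constants are absolute. If all nonzero vectors of $M$ have length at least $3$, take
$$W=\tfrac12\sum_{\lambda\in M}\varphi_2(|z-\lambda|^2).$$
The summands have disjoint supports. This includes the case $k=0$.

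Otherwise choose a primitive $v\in M$ of length $a<3$; note that $a\ge\sqrt b$. Let $\operatorname{pr}$ be the projection onto the Hermitian complement $v^\perp$. For $\mathbb Zv\subset M'\subset M$, the projection of a basis of $M'/\mathbb Zv$ has Gram determinant $h(M')/a^2$. So $\overline M=\operatorname{pr}M$ is discrete of rank $k-1$ and satisfies the hypothesis with $b/9$. Induction gives $\overline W$ on $v^\perp$ with $|\overline W-\ell_{\overline M}|\le\overline K:=9C_0^k/b$.

Let $q(u)=u^2$ for $|u|\le\pi/a$, and $q(u)=2\pi|u|/a-\pi^2/a^2$ otherwise. On $\mathbb C$, the function
$$W_1(\zeta)=\log|2\sin(\pi\zeta/a)|^2-q(\operatorname{Im}\zeta)$$
is $\frac12$-psh because $q''\le2$. It satisfies $W_1=\ell_{a\mathbb Z}+O(1/b)$.

Put $r=\sqrt b/6$. As $\lambda$ runs through representatives of $M/\mathbb Zv$, the tubes
$$\{z=\lambda+\zeta v/a+w:\ \zeta\in\mathbb C,\ w\in v^\perp,\ |w|<r\}$$
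are disjoint. Define $W=\overline W\circ\operatorname{pr}$ outside the tubes and $W=\max\{\overline W\circ\operatorname{pr},\,W_1(\zeta)-K\}$ inside them. Choose $K=\overline K+O(1/b)$ so that the first entry dominates for $r/2<|w|<r$. Then $W$ is $\frac12$-psh.

Inside a tube, $\ell_{\overline M}\circ\operatorname{pr}=\log|w|^2$ and $\ell_M=\max\{\log|w|^2,\ell_{a\mathbb Z}(\zeta)\}+O(1/b)$. Outside the tubes, both $\ell_{\overline M}\circ\operatorname{pr}$ and $\ell_M$ lie in $[\log r^2,0]$. Hence $|W-\ell_M|\le\overline K+O(1/b)$, which is at most $C_0^{k+1}/b$ if $C_0$ is large. ∎

## 3. A potential with poles along affine spans

In §§3–4, $n$ is larger than an absolute constant and $\Lambda\subset V$ is a discrete subgroup satisfying $\mathrm G(n,1)$. We prove the following analytic form of Theorem B.

**Theorem 3.1.** *Put $\delta=2(\log n)/n$ and $\theta=e^{-4\delta}-1/n$. There is a $\Lambda$-periodic $(1+\delta)$-psh function $u$ on $V$ with $u=\theta\ell_\Lambda+O(1)$.*

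We may enlarge $V$ and restrict $u$ afterwards, so assume $\dim V>n$. Set
$$\beta=\frac{\log n}{n^2},\qquad T=\exp(n^{5/2}),\qquad\alpha=\frac{\delta}{2\log T}.$$

**Lemma 3.2.** *Let $M\subset\Lambda$ have rank at most $n$. Then $h_{\mathbb R}(M)\ge1$. If $h_{\mathbb R}(M)\le T^{2n}$, then $h(M')\ge1$ for all subgroups $M'\subset M$.*

*Proof.* For both statements we may assume $h_{\mathbb R}(M)\le T^{2n}$. Nonzero vectors of $\Lambda$ have length at least $1$. Hermite reduction gives a basis of $M$ with $\prod|v_i|\le2^{n^2}T^n\le e^{n^4}$. So $\mathrm G(n,1)$ gives $h_{\mathbb R}(M)\ge h(M)\ge1$.

The same argument applies to $M'$ if $h_{\mathbb R}(M')\le T^{2n}$. Otherwise Lemma 2.1(b) gives $h(M')\ge h_{\mathbb R}(M')h(M)/h_{\mathbb R}(M)\ge1$. ∎

Fix a centre $x\in V$, and identify $\Lambda$ with $\Lambda\oplus0\subset\Lambda\oplus\mathbb Z$. Let $P\subset\Lambda\oplus\mathbb Z$ be primitive of rank $p$, and put $M_P=P\cap\Lambda$. We attach two determinants to $P$:

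- $E(P)$ is its real Gram determinant for the Euclidean norm $|(\lambda,q)|^2=|\lambda-qx|^2+q^2T^2$.
- For $z\in V$ and $s>0$, $\Delta_{z,s}(P)$ is the Hermitian Gram determinant of the image of a basis under $(\lambda,q)\mapsto(\lambda-qz,\,q\sqrt s)\in V\oplus\mathbb C$.

Define
$$\kappa_{z,s}(P)=e^{2\delta p-\beta p^2}E(P)^\alpha\,\Delta_{z,s}(P).$$
The essential factor is $\Delta_{z,s}$. The factor $E^\alpha$ will make our family finite, and $e^{-\beta p^2}$ makes submodularity strict.

Indeed, suppose that $P,P'$ are incomparable under inclusion, with ranks $p,p'$ and intersection of rank $p_0$. Then
$$(p+p'-p_0)^2+p_0^2-p^2-p'^2=2(p-p_0)(p'-p_0)\ge2.$$
Lemma 2.1(a), applied to both determinants, therefore gives
$$\kappa_{z,s}(P\vee P')\,\kappa_{z,s}(P\cap P')\le e^{-2\beta}\kappa_{z,s}(P)\,\kappa_{z,s}(P'). \tag{3.1}$$

Call $P$ *affine* if $P\not\subset\Lambda$. In that case $P=M_P\oplus\mathbb Z(\lambda,q)$ with $q\ge1$, and we put
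$$F_P=\lambda/q+\operatorname{span}_{\mathbb C}M_P,\qquad d_P(z)=\operatorname{dist}(z,F_P)^2 .$$
Inclusion of affine subgroups implies inclusion of the corresponding subspaces. Also
$$\Delta_{z,s}(P)=q^2h(M_P)\,(d_P(z)+s).$$
If $P$ is not affine, then $\Delta_{z,s}(P)=h(P)$ is independent of $z$ and $s$.

For $p\le n$ we have $E(P)\ge h_{\mathbb R}(M_P)\ge1$ and $\beta p\le\delta$. Call $P$ *admissible* if $p\le n$ and $E(P)\le T^{2n}$. By Lemma 3.2, an admissible $P$ has $h(M_P)\ge1$. Hence, for admissible $P$,
$$\kappa_{z,s}(P)\ge1\qquad\text{if $P$ is not affine}, \tag{3.2}$$
$$\kappa_{z,s}(P)=\frac{d_P(z)+s}{y(P)},\quad 0<y(P)\le e^{-\delta p}E(P)^{-\alpha}\qquad\text{if $P$ is affine}. \tag{3.3}$$
Equation (3.3) defines the weight $y(P)$, which is independent of $z$ and $s$.

For $1/n\le\tau\le1$, let $\mathcal N_\tau$ be the set of admissible affine $P$ with $y(P)>\tau$, and put $\mathcal N=\mathcal N_{1/n}$. These sets are finite, since a Euclidean lattice has finitely many sublattices of bounded covolume.

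By (3.3), every $P\in\mathcal N$ has $p<n/2$ and $E(P)<T^n$. Lemma 2.1(a) for $E$, together with $E\ge1$ in rank at most $n$, now shows that
$$P,P'\in\mathcal N\ \Longrightarrow\ P\vee P'\text{ and }P\cap P'\text{ are admissible}. \tag{3.4}$$

Let $\Phi_\tau$ be the function of Lemma 2.2 for the subspaces $F_P$, $P\in\mathcal N_\tau$, with weights $y(P)-\tau$.

**Proposition 3.3.** *The function $\Phi_\tau$ is $1$-psh.*

*Proof.* Fix $z$ and put $s(c)=(\tau+v(z,c))/c$. This is a positive decreasing function of $c\ge1$.

Every admissible affine $Q$ satisfies $y(Q)-cd_Q(z)\le\tau+v(z,c)$, because either $Q\in\mathcal N_\tau$ or $y(Q)\le\tau$. With (3.2) and (3.3), this gives
$$\kappa_{z,s(c)}(Q)\ge1/c\qquad\text{for every admissible }Q. \tag{3.5}$$
Equality holds if $Q\in\mathcal N_\tau$ is active with parameter $c$.

Let $P,P'$ be active with parameters $c\le c'$, and suppose that they are incomparable. Put $Q=P\cap P'$. By (3.4) and (3.5),
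$$\kappa_{z,s(c')}(P\vee P')\ge 1/c'=\kappa_{z,s(c')}(P').$$
So (3.1) gives $\kappa_{z,s(c')}(Q)<\kappa_{z,s(c')}(P)$.

The ratio $\kappa_{z,s}(Q)/\kappa_{z,s}(P)$ is nonincreasing in $s$. If $Q$ is affine, it is a constant times $(d_Q+s)/(d_P+s)$, where $d_Q\ge d_P$. Otherwise it is a constant times $1/(d_P+s)$. Since $s(c)\ge s(c')$, we obtain
$$\kappa_{z,s(c)}(Q)<\kappa_{z,s(c)}(P)=1/c,$$
contradicting (3.5). Thus the active subspaces form a chain, and Lemma 2.2 applies. ∎

Inequality (3.1) also controls how two of the subspaces can approach each other.

**Lemma 3.4.** *Let $P,P'\in\mathcal N$ be incomparable. Suppose that $d_P(z),d_{P'}(z)\le s$, where $0<s<1/(4n^2)$. Then $Q=P\cap P'$ is affine, and*
$$d_Q(z)\le4n^2s,\qquad y(Q)\,y(P\vee P')\ge e^{2\beta}y(P)\,y(P').$$

*Proof.* We have $\kappa_{z,s}(P),\kappa_{z,s}(P')\le2ns$ and $\kappa_{z,s}(P\vee P')\ge s$. By (3.1), $\kappa_{z,s}(Q)\le4n^2s<1$. So $Q$ is affine by (3.2), and $d_Q(z)\le4n^2s$ by (3.3). For the last inequality, let the parameter $s$ in (3.1) tend to infinity. ∎

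## 4. Removing the additional poles

Write $\ell=\ell_\Lambda$ and $B=\{z:|z-x|<T\}$. If $\lambda\in\Lambda$ and $|\lambda-x|\le2T$, then $P_\lambda=\mathbb Z(\lambda,1)$ is admissible, and
$$y(P_\lambda)\ge e^{-2\delta}(5T^2)^{-\alpha}\ge e^{-4\delta}=\theta+1/n .$$
Thus $P_\lambda\in\mathcal N$, and the upper bounds of Lemma 2.2 give
$$\Phi_{1/n}\le\theta\ell+1\quad\text{on }B. \tag{4.1}$$

We will modify $\Phi_{1/n}$ near its poles so that it also has a lower bound $\theta\ell-K$, with $K$ much smaller than $T^2$.

**Step 1: a function near one subspace.** For $P\in\mathcal N$, the set $\Lambda_P=\{\lambda:(\lambda,1)\in P\}$ is empty or a coset of $M_P$.

Let $z\in B$ satisfy $d_P(z)<1/(5n^2)$. Then every $\lambda\in\Lambda\setminus\Lambda_P$ has $|z-\lambda|^2\ge1/(5n^2)$. Otherwise Lemma 3.4 would apply to $P$ and $P_\lambda$, whose intersection is $0$ and so is not affine. Hence $|\ell-\ell_{\Lambda_P}|\le\log(5n^2)$ at $z$.

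By Lemma 3.2, Lemma 2.3 applies to $M_P$ with $b=1$. Translate the resulting function by a point of $\Lambda_P$ and multiply it by $\theta$. If $\Lambda_P$ is empty, take the zero function instead. We obtain a $\frac12$-psh function $W_P$ with
$$|W_P-\theta\ell|\le e^{n^2}\quad\text{on }\{z\in B:d_P(z)<1/(5n^2)\}. \tag{4.2}$$

**Step 2: a function near all the subspaces.** For $0\le j\le J:=n^2$, put
$$\tau_j=e^{-\beta j},\qquad Z_j=\bigcup_{P\in\mathcal N_{\tau_j}}F_P,\qquad r_j(z)=\operatorname{dist}(z,Z_j)^2,$$
$$K_j=e^{n^2}n^{4j},\qquad U_j=\{z\in B:r_j(z)<e^{-K_j}\}.$$
Note that $\tau_J=1/n$.

*Claim. There is a $1$-psh function $\psi_j$ on $U_j$ with $|\psi_j-\theta\ell|\le K_j$.*

For $j=0,1$ the set $U_j$ is empty, because $y(P)\le e^{-\delta}\le\tau_1$. Suppose that $\psi_j$ is given, with $1\le j<J$. Put
$$O=\{z\in U_{j+1}:r_{j-1}(z)>e^{-K_{j+1}/2}\}.$$
Since $r_j\le r_{j-1}$, the sets $O$ and $U_j$ cover $U_{j+1}$.

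For $z\in O$ there is an inclusion-maximal member $P$ of $\mathcal N_{\tau_{j+1}}$ with $d_P(z)<e^{-K_{j+1}}$. We show that it is unique. If $P'$ were another, then $P$ and $P'$ would be incomparable, and maximality and (3.4) would give $y(P\vee P')\le\tau_{j+1}$. Lemma 3.4 would then give
$$y(P\cap P')>e^{2\beta}\tau_{j+1}=\tau_{j-1},$$
and hence $r_{j-1}(z)\le4n^2e^{-K_{j+1}}$. This contradicts $z\in O$.

It follows that $P=P(z)$ is locally constant on $O$. So
$$\Psi(z)=W_{P(z)}(z)+\tfrac12\Phi_{\tau_j}(z)$$
is $1$-psh on $O$.

In $\Phi_{\tau_j}$, the subspaces making up $Z_{j-1}$ have weight at least $\tau_{j-1}-\tau_j\ge n^{-3}$. By Lemma 2.2 and (4.2),
$$\theta\ell-K_j+\tfrac12\log\min\{1,r_j\}\ \le\ \Psi\ \le\ \theta\ell+K_j+\min\{0,\,1+\tfrac12n^{-3}\log r_{j-1}\}.$$
On the other hand, $\psi_j-3K_j$ lies between $\theta\ell-4K_j$ and $\theta\ell-2K_j$. On $O\cap U_j$ we therefore have:

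- $\Psi\ge\psi_j-3K_j$ where $r_j>e^{-2K_j}$. This condition holds near every point of $U_{j+1}\setminus U_j$.
- $\Psi\le\theta\ell+K_j+1-nK_j/8\le\psi_j-3K_j$ where $r_{j-1}<e^{-K_{j+1}/4}$. This condition holds near every point of $U_{j+1}\setminus O$.

The gluing principle gives a $1$-psh function $\psi_{j+1}=\max\{\psi_j-3K_j,\Psi\}$ on $U_{j+1}$. It lies between $\theta\ell-4K_j$ and $\theta\ell+K_j$. This proves the claim.

**Step 3: a function on the ball.** Define $\psi^x=\max\{\psi_J-3K_J,\Phi_{1/n}\}$ on $U_J$, and $\psi^x=\Phi_{1/n}$ on $B\setminus U_J$. Where $r_J>e^{-2K_J}$ we have $\Phi_{1/n}\ge-2K_J$, while $\psi_J-3K_J\le-2K_J$ throughout $U_J$. So $\psi^x$ is $1$-psh on $B$. By (4.1),
$$\theta\ell-4K_J\le\psi^x\le\theta\ell+1. \tag{4.3}$$
Since $\log K_J=O(n^2\log n)$ and $\log T=n^{5/2}$, we have
$$4K_J+1<\delta T^2/4. \tag{4.4}$$

**Step 4: varying the centre.** Put
$$u_0(z)=\sup\{\psi^x(z)-\delta|z-x|^2:\ x\in V,\ |z-x|<T\}.$$
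Taking $x=z$ shows that $u_0$ satisfies the bounds (4.3). By (4.4), centres with $|z-x|\ge T/2$ do not affect the supremum.

On a ball $|z-z_1|<T/4$ we may therefore take the supremum over the fixed set $|x-z_1|<3T/4$. Each function in this family is defined and $(1+\delta)$-psh on that ball. So the upper semicontinuous regularization $u_0^*$ is $(1+\delta)$-psh on $V$, and it still satisfies (4.3).

Since $\ell$ is periodic, the regularized supremum $u$ of all $\Lambda$-translates of $u_0^*$ has the same properties and is periodic. This proves Theorem 3.1. ∎

**Proof of Theorem B.** The class $c_1(L)$ is represented by $\omega=\frac i2\partial\bar\partial|z|^2$. Apply Theorem 3.1 to the norm $|z|/R$. We obtain a function $u$ on $A$, locally bounded off $0$ and equal to $\theta\log|z|^2+O(1)$ near $0$, such that
$$\frac{1+\delta}{\pi R^2}\,\omega+\frac{i}{2\pi}\partial\bar\partial u\ge0 .$$
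Pull this current back to the normalization of an irreducible curve $C\ni0$. The result is a positive measure of total mass $(1+\delta)(L\cdot C)/(\pi R^2)$. Its atoms over $0$ have total mass $\theta\operatorname{mult}_0C$. Hence
$$\varepsilon(L)\ge\frac{\pi R^2\theta}{1+\delta}\ge\pi R^2\Big(1-5\delta-\frac1n\Big)\ge\pi R^2\Big(1-\frac{11\log n}n\Big).\qquad∎$$

## 5. Random period lattices

Fix a type $d_1\mid\dots\mid d_g$. Put $\chi=\prod d_i$, $p_i=d_i/\chi^{1/g}$ and $D=\operatorname{diag}(p_i)$. Then $\prod p_i=1$ and $p_g/p_i\in\mathbb Z$.

Let $X$ be a random real symmetric $g\times g$ matrix whose entries on and above the diagonal are independent and uniform in $[0,p_g]$. For a positive integer $N$ put
$$\Lambda=\{N(Xm+Dm')+im/N:\ m,m'\in\mathbb Z^g\}\subset\mathbb C^g. \tag{5.1}$$
This lattice has covolume $1$. The standard Hermitian form multiplied by $\chi^{1/g}$ is a polarization of the given type on $\mathbb C^g/\Lambda$. For Theorem C it suffices to show that some lattice (5.1) satisfies $\mathrm G(n,R)$ for the standard form, where $\pi R^2=ge^{-1-1/n}$.

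We let $N\to\infty$ with all other data fixed. Implied constants in this section may depend on those data.

Write a $k$-tuple of lattice vectors, $k\le n$, as a $g\times k$ matrix $v$, and let $\mathbf m=N\operatorname{Im}v\in\mathbb Z^{g\times k}$. Call $v$ *short* if its columns have length at most $\rho=Re^{n^4}$.

Consider integer matrices $\mathbf m$ of rank $k$ with columns of length at most $\rho N$. Call such a matrix *exceptional* if the lattice $\mathbb Z^g\cap\mathbf m\mathbb R^k$ has covolume at most $N^{k-1/4}$, and *regular* otherwise. Call $v$ regular if its matrix $\mathbf m$ is regular.

**Lemma 5.1.** *With probability $1-o(1)$, every short $\mathbb R$-linearly independent tuple of at most $n$ vectors of $\Lambda$ is regular.*

*Proof.* A rank $k$ sublattice of $\mathbb Z^g$ of covolume at most $Y$ has a basis whose lengths are at least $1$ and have product $O(Y)$. Sorting the lengths dyadically shows that there are $O(Y^g(\log Y)^k)$ such sublattices. Each contains $O(N^k)$ vectors of length at most $\rho N$. So there are $O(N^{g(k-1/4)+k^2+1})$ exceptional matrices.

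Fix $\mathbf m$ of rank $k$, and choose a set $I$ of $k$ independent rows. Condition on all entries of $X$ except the $X_{il}=X_{li}$ with $i\notin I$ and $l\in I$. The rows $i\notin I$ of $X\mathbf m$ are then independent and uniform modulo $p_i\mathbb Z^k$. So $\mathbf m$ comes from a short tuple with probability $O(N^{-k(g-k)})$. The probability that some exceptional matrix does so is $O(N^{-g/4+2k^2+1})=o(1)$.

It remains to consider a short independent tuple for which the columns $m_i$ of $\mathbf m$ are dependent. Nonzero real vectors in $\Lambda$ have length at least $Np_1$, so $m_1\ne0$ for large $N$. Choose $j\ge1$ such that $m_1,\dots,m_j$ are independent and $m_{j+1}$ lies in their span.

The group $M=\sum_{i\le j+1}\mathbb Zv_i$ has covolume $O(1)$. The kernel of $\operatorname{Im}$ on $M$ is generated by one vector, of length at least $Np_1$. Therefore $\operatorname{Im}M$ has covolume $O(1/N)$, and $N\operatorname{Im}M\subset\mathbb Z^g$ has covolume $O(N^{j-1})$. So $(m_1,\dots,m_j)$ is exceptional for large $N$, a case already counted. ∎

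Put $\nu=k(k-1)/2$; note that $g\ge2\nu+2$. Let $\mathcal X$ be the set of real skew $k\times k$ matrices $\xi$ such that $p_g\xi$ is rational. Write $|\xi|$ for the largest absolute value of an entry, and put
$$w(\xi)=\prod_{i=1}^g\operatorname{den}(p_i\xi)^{-1},$$
where $\operatorname{den}$ is the least common denominator of the entries. The next estimate is the source of uniformity in the type.

**Lemma 5.2.** *For every $u>0$,*
$$\sum_{\xi\in\mathcal X,\ 0<|\xi|\le u}w(\xi)\le2(3u)^\nu.$$

*Proof.* For $0<|\xi|\le u$ we have $\operatorname{den}(p_i\xi)^{-1}\le\min\{1,p_iu\}$. Hence
$$w(\xi)\le\prod_i\min\{1,p_iu\}^{\nu/g}\ \prod_i\operatorname{den}(p_i\xi)^{(\nu-g)/g}.$$
For each $i$,
$$\sum_{|\xi|\le u}\operatorname{den}(p_i\xi)^{\nu-g}\le\sum_{q\ge1}q^{\nu-g}(2qp_iu+1)^\nu\le2\cdot3^\nu\max\{1,p_iu\}^\nu .$$
Hölder's inequality with $g$ equal exponents bounds the required sum by $2\cdot3^\nu\prod_i(p_iu)^{\nu/g}=2(3u)^\nu$. ∎

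**Lemma 5.3.** *Let $S$ be a positive definite Hermitian $k\times k$ matrix with operator norm $\|S\|$. Then*
$$\limsup_{N\to\infty}\ \mathbb E\sum_{v\in\Lambda^k\ \mathrm{regular}}e^{-\pi\operatorname{tr}(Sv^*v)}\le\big(1+4(3\|S\|)^\nu\big)(\det S)^{-g}.$$

*Proof.* Write $S=S_1+iS_2$ with $S_1,S_2$ real, and put $S_0=S_1-S_2S_1^{-1}S_2^{\mathsf T}$. For real row vectors $a,b$,
$$(a+ib)S(a+ib)^*=(a-bS_2S_1^{-1})S_1(a-bS_2S_1^{-1})^{\mathsf T}+bS_0b^{\mathsf T}.$$
We have $0<S_0\le S_1\le\|S\|I$ and $\det S_0\det S_1=(\det S)^2$.

*Averaging over $X$.* Fix a regular $\mathbf m$, and apply Poisson summation to the sum over $\mathbf m'\in\mathbb Z^{g\times k}$. The frequencies are the real $g\times k$ matrices $\Xi$ with $D\Xi$ integral. The term of frequency $\Xi$ depends on $X$ through the character $e^{2\pi i\operatorname{tr}(\Xi^{\mathsf T}X\mathbf m)}$.

This character has mean zero unless $\mathbf m\Xi^{\mathsf T}+\Xi\mathbf m^{\mathsf T}=0$. Since $\mathbf m$ has rank $k$, that equation says that $\Xi=\mathbf m\xi$ with $\xi$ skew. Taking absolute values of the Gaussian Fourier transforms, we find that the expected contribution of $\mathbf m$ is at most
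$$N^{-gk}(\det S_1)^{-g/2}\sum_{\xi:\ D\mathbf m\xi\text{ integral}}e^{-\pi\operatorname{tr}(\mathbf mA_\xi\mathbf m^{\mathsf T})/N^2},\qquad A_\xi=S_0+\xi S_1^{-1}\xi^{\mathsf T}. \tag{5.2}$$

*Discarding large $\xi$.* By regularity, $\mathbf m\mathbb Z^k$ has index $q=O(N^{1/4})$ in $\mathbb Z^g\cap\mathbf m\mathbb R^k$. For every $\xi$ in (5.2), $p_g\mathbf m\xi$ is integral, so $qp_g\xi$ is integral.

Regularity also implies that the least singular value of $\mathbf m/N$ is at least $cN^{-1/4}$ for some constant $c>0$. So the exponential in (5.2) is at most $\exp(-c'N^{-1/2}|\xi|^2)$ with $c'>0$. There are $O(N^{gk})$ regular matrices, and for each of them $\xi$ lies on a grid of spacing at least a constant times $N^{-1/4}$. Thus the terms with $|\xi|>N^{1/2}$ contribute $o(1)$ in total.

*Summing over $\mathbf m$.* For each remaining $\xi$, enlarge the sum to all integer matrices $\mathbf m$ with $D\mathbf m\xi$ integral. This sum factors over the rows, and row $i$ ranges over
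$$\Gamma_i=\{m\in\mathbb Z^k:p_im\xi\in\mathbb Z^k\}.$$
The index of $\Gamma_i$ in $\mathbb Z^k$ is at least $\operatorname{den}(p_i\xi)$. Since $\Gamma_i\supset q(p_g/p_i)\mathbb Z^k$, the dual lattice $\Gamma_i^*$ lies on a grid of spacing at least a constant times $N^{-1/4}$. Also $\|A_\xi\|=O(N)$. Poisson summation gives
$$N^{-k}\sum_{m\in\Gamma_i}e^{-\pi mA_\xi m^{\mathsf T}/N^2}=\frac{(\det A_\xi)^{-1/2}}{[\mathbb Z^k:\Gamma_i]}\sum_{u\in\Gamma_i^*}e^{-\pi N^2uA_\xi^{-1}u^{\mathsf T}},$$
and the last sum is $1+o(1)$, uniformly in these $\xi$.

Finally, $\det A_\xi\ge(1+|\xi|^2/\|S\|^2)\det S_0$. The upper limit in the lemma is therefore at most
$$(\det S)^{-g}\sum_{\xi\in\mathcal X}w(\xi)\big(1+|\xi|^2/\|S\|^2\big)^{-g/2}.$$
Split the nonzero $\xi$ into the ranges $|\xi|\le\|S\|$ and $2^{j-1}\|S\|<|\xi|\le2^j\|S\|$ for $j\ge1$. By Lemma 5.2 and the inequality $1+4^{j-1}\ge2^j$, the sum is at most
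$$1+2(3\|S\|)^\nu\sum_{j\ge0}2^{j(\nu-g/2)}\le1+4(3\|S\|)^\nu.\qquad∎$$

**Proof of Theorem C.** Call a short regular $k$-tuple $v$ *bad* if $G=v^*v/R^2$ has determinant less than $1$. Note that $\|G\|\le ne^{2n^4}$.

Put $\eta=e^{-3n^5}$. For a bad tuple, rounding $G+2\eta I$ gives a Hermitian matrix $G'$ with entries in $(\eta/n)\mathbb Z[i]$ such that
$$G+\eta I\le G'\le G+3\eta I.$$
For large $n$,
$$\det G'\le1+3\eta n(ne^{2n^4}+1)^{n-1}\le e^{1/(2n)}.$$
The possible $G'$ lie in a set of at most $e^{4n^5k^2}$ matrices that is independent of $N$ and $X$.

Put $S=e^{1+1/n}G'^{-1}$. Then
$$\pi\operatorname{tr}(Sv^*v)=g\operatorname{tr}(G'^{-1}G)\le gk,\qquad\det S\ge e^{k+k/(2n)},\qquad1+4(3\|S\|)^\nu\le e^{4n^5k^2}.$$
Apply Lemma 5.3 and Markov's inequality to each $G'$. The upper limit of the probability that a bad $k$-tuple exists is at most
$$\exp\Big(8n^5k^2-\frac{gk}{2n}\Big)\le\exp\Big(-\frac{gk}{4n}\Big),$$
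because $k\le n$ and $g\ge32n^7$. The sum over $k\ge1$ is less than $1/2$.

Together with Lemma 5.1, this shows that for large $N$ the lattice (5.1) satisfies $\mathrm G(n,R)$ with positive probability. ∎

## 6. Proof of Theorem A

The moduli space of a fixed polarization type is irreducible. In a family, the condition $\varepsilon(L)>c$ is Zariski open for rational $c>0$, because it expresses ampleness on the blow-up. The existence of a divisor in $|mL|$ with at least a given multiplicity at $0$ is a closed condition. So a very general member maximizes $\varepsilon$ and minimizes $\mu$. It suffices to find one example for each of the two bounds.

### The lower bound for $\varepsilon$

Apply Theorems B and C with $n=\lfloor(g/32)^{1/7}\rfloor$. They give an example with
$$\varepsilon(L)\ge e^{-1/n}\Big(1-\frac{11\log n}n\Big)\frac ge\,\chi^{1/g}.$$
Since $L^g=g!\,\chi$ and $(g!)^{1/g}=(g/e)(1+O(g^{-1}\log g))$, this is the required bound.

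### The upper bound for $\mu$

Here implied constants are absolute. Put $\gamma=(g!)^{1/g}$ and $\eta=6(\log g)/g$. For $j=1,2$, define $r_j$ by $\pi r_j^2=\gamma e^{j\eta}$. The ball $B_j\subset\mathbb C^g$ of radius $r_j$ about $0$ has volume $g^{6j}$.

Let $f_j$ be the uniform probability density on $B_j$, and let $F_j$ be its periodization under the lattice (5.1). On $A=\mathbb C^g/\Lambda$,
$$\|F_j-1\|_2^2=\sum_{\lambda\in\Lambda}(f_j*f_j)(\lambda)-1 .$$
For $m\ne0$, the vector $Xm$ is uniform modulo $D\mathbb Z^g$. So for large $N$ the expectation of the sum over $\lambda\ne0$ is a Riemann sum in $m/N$, and it tends to $\int f_j*f_j=1$. The term $\lambda=0$ equals $g^{-6j}$. We may therefore fix $\Lambda$ with
$$\|F_j-1\|_2^2\le2g^{-6}\qquad(j=1,2). \tag{6.1}$$
In particular, the image of $B_1$ fills more than half of $A$, so it meets each of its translates. Hence the Voronoi cell $Q$ of $\Lambda$ lies in the ball of radius $r=2r_1=O(\sqrt g)$.

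Let $0\ne s\in H^0(A,mL)$, and give $L$ a metric of translation-invariant curvature. Put
$$\psi=\frac{\log\|s\|^2}{m\chi^{1/g}},\qquad t=\frac{\operatorname{ord}_0s}{m\chi^{1/g}}.$$
Then $\psi$ is $\pi$-psh. Scale $s$ so that $\max\psi=\psi(x)=0$ for some $x$.

We first show that $\|\psi\|_2=O(g^{3/2})$. A nonpositive subharmonic function $u$ on $|\zeta|<2$ satisfies $\int_0^1u(\zeta)^2d\zeta=O(u(0)^2)$. This follows from the Riesz representation, because each Green or Poisson kernel has $L^2[0,1]$-norm at most a constant times its value at $0$. For $z\in\partial Q$, apply this to
$$u(\zeta)=\psi(x+\zeta z)+\pi|\zeta z|^2-4\pi r^2 .$$
It gives $\int_0^1\psi(x+\zeta z)^2d\zeta=O(g^2)$. In polar coordinates on $Q$, the radial density is $2g\zeta^{2g-1}\le2g$. Thus $\|\psi\|_2^2=O(g^3)$.

The mean of $\psi+\pi|z|^2$ over the ball of radius $\rho$ about $0$, minus $t\log\rho^2$, is nondecreasing in $\rho$. To see this, restrict to complex lines through $0$. Comparing the radii $r_1$ and $r_2$ and using (6.1), we get
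$$t\eta\le\gamma(e^{2\eta}-e^\eta)+\int_A\psi\,(F_2-F_1)\le\gamma\eta e^{2\eta}+O(g^{-3/2}).$$
So $t\le\gamma(1+O(g^{-1}\log g))$ for all $m$ and $s$. This proves Theorem A. ∎

**Proof of the Corollary.** Choose a lattice $\Lambda'\supset\Lambda$ of index $r$. The alternating form of $r^2L$ is integral on $\Lambda'$, so it defines a polarization $L'$ on $A'=V/\Lambda'$ with $L'^g=r^{2g}L^g/r$.

For a very general compatible complex structure, Theorem A applies to $(A',L')$. The isogeny $A\to A'$ induces a finite map from the blow-up of its kernel to the blow-up of $0$. So the Seshadri constant of $r^2L$ at the $r$ points of the kernel equals $\varepsilon(L')$. Very general points do at least as well, by openness of ampleness. ∎

## References

[Ba] Th. Bauer, *Seshadri constants and periods of polarized abelian varieties*, Math. Ann. 312 (1998), 607–623.

[BSz] Th. Bauer and T. Szemberg, *Local positivity of principally polarized abelian threefolds*, J. reine angew. Math. 531 (2001), 191–200.

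[BS] P. Buser and P. Sarnak, *On the period matrix of a Riemann surface of large genus*, Invent. Math. 117 (1994), 27–56.

[De] O. Debarre, *Seshadri constants of abelian varieties*, The Fano Conference, Univ. Torino, 2004, 379–394.

[DP] J.-P. Demailly and M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004), 1247–1274.

[EL] L. Ein and R. Lazarsfeld, *Singularities of theta divisors and the birational geometry of irregular varieties*, J. Amer. Math. Soc. 10 (1997), 243–258.

[EV] M. Entov and M. Verbitsky, *Unobstructed symplectic packing for tori and hyper-Kähler manifolds*, J. Topol. Anal. 8 (2016), 589–626.

[Gr] D. Grayson, *Reduction theory using semistability*, Comment. Math. Helv. 59 (1984), 600–634.

[HJ] R. Horn and C. Johnson, *Matrix Analysis*, 2nd ed., Cambridge Univ. Press, 2013.

[LU] A. Laface and L. Ugaglia, *Irrational Seshadri constants from dihedral orbits*, arXiv:2609.26521.

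[La] R. Lazarsfeld, *Lengths of periods and Seshadri constants of abelian varieties*, Math. Res. Lett. 3 (1996), 439–447.

[LW] F. Luef and X. Wang, *Gaussian Gabor frames, Seshadri constants and generalized Buser–Sarnak invariants*, arXiv:2107.04988.

[Ro] S. Rollenske, *Transforming local positivity: from minimal valuations to irrational Seshadri constants*, arXiv:2611.18289.

[St] A. Steffens, *Remarks on Seshadri constants*, arXiv preprint, July 1995; Math. Z. 227 (1998), 505–510.

[Te] J. Tevelev, *On OpenAI's proof of the Nagata conjecture*, arXiv:2610.30050.
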